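\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\HH}{\mathcal H}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\IH}{I\!H}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hh}{\mathsf h}
\newcommand{\pp}{\mathsf p}
\newcommand{\vv}{\mathsf v}
\newcommand{\ee}{\mathsf e}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Hodge numbers of projective varieties of given degree}
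\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hodge number $h^{p,q}$, $p+q\le n$, of an $n$-dimensional complex projective variety of degree $d$ is at most that of a smooth hypersurface of degree $d$ and dimension $p+q$. Arbitrary singularities are allowed if one uses intersection cohomology, and in this generality the bound is always attained. The result follows from a B\'ezout inequality for the Hodge numbers of the components of an intersection of ample divisors.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Hodge numbers and the degree}
The degree of a projective variety limits the size of its cohomology. The simplest instance is the genus of a curve of degree $d$, which is at most the genus $(d-1)(d-2)/2$ of a smooth plane curve. In higher dimension the problem is to find the largest value of each Hodge number on varieties of given dimension and degree.

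By a {\em variety} we mean an irreducible complex algebraic variety. The intersection cohomology group $\IH^k(X;\Q)$ of a projective variety $X$ carries a pure Hodge structure of weight $k$, and we denote its Hodge numbers by $h^{p,q}(X)$, $p+q=k$. For smooth $X$ these are the usual Hodge numbers. By Poincar\'e duality it is enough to consider $p+q\le\dim X$.

Let $V^k_d\subset\PP^{k+1}$ be a smooth hypersurface of degree $d$. For $p+q=k$ one has $h^{p,q}(V^k_d)=a^{p,q}(d)+\delta_{pq}$, where
\begin{equation}\label{eq:a}
a^{p,q}(d)=\#\Big\{x\in\Z^{k+2}\ :\ 0<x_i<d,\quad \sum x_i=(q+1)d\Big\},
\end{equation}
see \cite{Griffiths}. We show that no other variety has larger Hodge numbers.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $X\subset\PP^{n+e}$, $e\ge1$, be a projective variety of dimension $n$ and degree $d$ which is not contained in a hyperplane. Then, for $1\le p+q\le n$, we have
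$$h^{p,q}(X)\le h^{p,q}\big(V^{p+q}_{d-e+1}\big).$$
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d\ge2$ and $1\le p+q\le n$. The maximum of $h^{p,q}(X)$ over all projective varieties of dimension $n$ and degree $d$ equals $h^{p,q}(V^{p+q}_d)$. For $p+q=n$ this is also the maximum over smooth varieties. If $a^{p,q}(d)>0$, then any variety attaining the maximum is a hypersurface in its linear span.
\end{corollary}

For example, put $m=d-e+1$. The Picard number of a smooth variety as in Theorem \ref{thm:main} is at most $m(2m^2-6m+7)/3$, whatever its dimension. Also, $h^{p,q}(X)=0$ as soon as $(q+1)m<p+q+2\le n+2$.

For the geometric genus $h^{n,0}$ the sharp bound is known in each codimension, by the work of Castelnuovo and Harris \cite{Harris}. Bounds for the other Hodge numbers follow from bounds for the Betti numbers, such as those of Milnor \cite{Milnor}, Laszlo and Viterbo \cite{LV}, and Zak \cite{Zak1}. The result closest to Theorem \ref{thm:main} is due to Zak \cite{Zak2}. He showed that among {\em smooth} varieties of {\em sufficiently high degree} the Betti number and each of the middle Hodge numbers are maximized by one and the same class of varieties. To our knowledge, the bound of Corollary \ref{cor:main} for all $p$, $q$ and $d$ was not known even for smooth varieties.

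\begin{remark}
We do not determine the maximum in a prescribed codimension $e\ge2$. For smooth varieties of fixed codimension $e\geq 2$ and large degree, the bounds of \cite{Harris, Zak1, Zak2} are stronger than Theorem \ref{thm:main}. Note also that our extremal examples for $p+q<n$ are singular.
\end{remark}

\subsection{B\'ezout inequalities for Hodge numbers}
The number of isolated solutions of a polynomial system is at most the number of solutions of a general system of the same degrees. Theorem \ref{thm:main} comes from an extension of this fact to solutions of positive dimension. For $p+q\le\dim X$ put
$$h^{p,q}_\pr(X)=h^{p,q}(X)-h^{p-1,q-1}(X).$$
These are the Hodge numbers of the primitive part of $\IH^{p+q}(X;\Q)$.

\begin{theorem}\label{thm:bezout}
Let $Z$ be a projective variety of dimension $n+c$, and let $s_1,\dots,s_c$ be arbitrary sections of ample globally generated line bundles $L_1,\dots,L_c$ on $Z$. Let $X_1,\dots,X_r$ be the $n$-dimensional irreducible components of the set $\{s_1=\dots=s_c=0\}$, and let $Y$ be the common zero set of general sections of $L_1,\dots,L_c$. Then, for $p+q=n$, we have
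\begin{equation}\label{eq:bezout1}
\sum_{j=1}^r h^{p,q}_\pr(X_j)\le h^{p,q}_\pr(Y).
\end{equation}
If each $L_i$ is a tensor product of two ample globally generated line bundles, then also
\begin{equation}\label{eq:bezout2}
\sum_{j=1}^r h^{p,q}(X_j)\le h^{p,q}(Y).
\end{equation}
\end{theorem}

The zero scheme of $s_1,\dots,s_c$ may be non-reduced and may have further components of larger dimension. For $n=0$ we recover the inequality of B\'ezout. For $n\geq 2$ the theorem is not an instance of semicontinuity, since both inequalities fail for arbitrary projective degenerations (see Example \ref{ex:nonample}).

The {\em ordinary} cohomology of a degenerate hypersurface or complete intersection has been compared with that of a general one by several authors. Maxim, P\u aunescu and Tib\u ar \cite{MPT} showed that the middle cohomology of a reduced projective hypersurface injects into that of a smooth one. Wan and Zhang \cite{WZ} and Pan, Zhang and Zhang \cite{PZZ} obtained asymptotically optimal Betti bounds by specializing perverse sheaves. Such comparisons do not give Theorem \ref{thm:bezout}, because the intersection cohomology of the components need not come from the cohomology of the zero set (see Example \ref{ex:cubic}).

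We deduce Theorem \ref{thm:bezout} from an inequality for the restriction of a pure Hodge module to an ample divisor (Theorem \ref{thm:key}). To prove it we pass to the cone over the divisor, where primitive intersection cohomology is accounted for by constituents of the vanishing cycles supported at the vertex. We then write the limiting mixed Hodge structure of a general pencil as a sum of non-negative contributions of all the constituents.

\begin{remark}
The tropical analogue of Theorem \ref{thm:main} is false. Bertrand, Brugall\'e and L\'opez de Medrano \cite{BBL} constructed singular tropical varieties of fixed dimension and degree whose tropical Hodge numbers are arbitrarily large.
\end{remark}

\section{Hodge modules and their restrictions to divisors}

We use M.~Saito's algebraic mixed Hodge modules \cite{Saito1, Saito2} and call them simply {\em modules}. This section fixes the notation and collects the standard facts that we need.

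\subsection{Hodge polynomials}
Pure modules of a given weight form a semisimple category. A simple module has irreducible support and is determined by its restriction to any open set which meets the support. The intersection complex $\IC_X$ of an $n$-dimensional variety $X$ is a simple module of weight $n$, and $H^k(X;\IC_X)=\IH^{n+k}(X;\Q)$. Direct images of pure modules under projective morphisms satisfy the decomposition theorem and the relative hard Lefschetz theorem.

For a mixed Hodge structure $T$ put
$$\hh(T)=\sum_p\dim\Gr_F^pT_\C\cdot y^p\in\Z[y,y^{-1}].$$
This polynomial is additive in exact sequences, and $\hh(T(-1))=y\,\hh(T)$. {\em Inequalities between Laurent polynomials are always understood coefficientwise.} For a bounded complex $N$ of modules on $Z$ and a locally closed subset $U\subset Z$ put
$$\chi(U;N)=\sum_k(-1)^k\,\hh\big(H^k_c(U;N|_U)\big).$$
It is additive both in $U$ and in $N$.

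From now on $Z$ is projective. For a module $M$ on $Z$ we write $\hh_k(M)=\hh(H^k(Z;M))$. Long exact sequences give $\hh_k(M)\le\hh_k(\Gr^WM)$, and likewise for the cohomology of a stalk. If $M$ is a direct sum of pure modules, the hard Lefschetz theorem shows that $\hh_k(M)=y^k\,\hh_{-k}(M)$ and that, for $k\le0$, the polynomial
$$\pp_k(M):=\hh_k(M)-y\,\hh_{k-2}(M)$$
is non-negative. It is the Hodge polynomial of the cokernel of the multiplication $H^{k-2}(Z;M)(-1)\to H^k(Z;M)$ by any ample class. In particular, for $\dim X=n$,
\begin{equation}\label{eq:ic}
\hh_0(\IC_X)=\sum_ph^{p,n-p}(X)\,y^p,\qquad \pp_0(\IC_X)=\sum_ph_\pr^{p,n-p}(X)\,y^p.
\end{equation}

\subsection{Restriction to an arbitrary divisor}\label{sec:restriction}
Let $L$ be an ample globally generated line bundle on $Z$, let $i:D\to Z$ be the zero set of a section of $L$, and let $M$ be a pure module of weight $w+1$ on $Z$. Modules on $D$ are regarded as modules on $Z$.

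Write $M=M'\oplus M''$, where $M''$ is the sum of the simple summands supported in $D$. The complex $i^*M'[-1]$ is a module of weights at most $w$, while $i^*M''=M''$.

\begin{definition}
We put $Q_D(M)=\HH^{-1}i^*M=i^*M'[-1]$ and
$$M_D=\Gr^W_wQ_D(M),\qquad K_D(M)=\bigoplus_{k<w}\Gr^W_kQ_D(M).$$
\end{definition}

All three operations commute with direct sums. The complement $Z\setminus D$ is affine, so $H^k_c(Z\setminus D;M')=0$ for $k<0$ by Artin's vanishing theorem \cite[4.1]{BBD}. Hence the restriction map
\begin{equation}\label{eq:weak}
H^{k-1}(Z;M')\to H^k(Z;Q_D(M))
\end{equation}
is bijective for $k<0$ and injective for $k=0$.

\begin{lemma}\label{lem:component}
Let $X\subset Z$ be a closed subvariety not contained in $D$, and let $X'$ be an irreducible component of $X\cap D$. Then $\IC_{X'}$ is a direct summand of $(\IC_X)_D$.
\end{lemma}

\begin{proof}
Put $n=\dim X'=\dim X-1$, and let $\nu:X^\nu\to X$ be the normalization. Remove from $X$ a closed subset not containing $X'$, so that $X^\nu$ and $X'$ become smooth, $X\cap D=X'$, and the reduced preimage $X''$ of $X'$ is \'etale over $X'$. On the remaining open set $\IC_X=\nu_*\Q_{X^\nu}[n+1]$, and thus $Q_D(\IC_X)=\nu_*\Q_{X''}[n]$. This module is pure of weight $n$ and has $\Q_{X'}[n]$ as a direct summand. The statement follows by semisimplicity of $(\IC_X)_D$.
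\end{proof}

\subsection{Restriction to a general divisor}\label{sec:general}
The letter $G$ denotes a general member of the linear system $|L|$. Choose a Whitney stratification of $Z$ for which $M$ is constructible and $D$ is a union of strata. By Bertini's theorem $G$ is transversal to all strata. Restriction to $G$ followed by the shift $[-1]$ is then exact on modules constructible for this stratification, and it takes pure modules of weight $k$ to pure modules of weight $k-1$. It commutes with restriction to $D$. Therefore
\begin{equation}\label{eq:commute}
M_G=M|_G[-1],\qquad (M_D)_G=(M_G)_D.
\end{equation}
Moreover, $(\IC_X)_G=\IC_{X\cap G}$, where the right-hand side means the sum over the components of $X\cap G$.

Over a dense open subset of $|L|$ the groups $H^k(Z;M_G)$ form variations of Hodge structure, so the polynomials $\hh_k(M_G)$ do not depend on the choice of a general $G$. By \eqref{eq:weak} and the hard Lefschetz theorem these variations are constant for $k\ne0$, and
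\begin{equation}\label{eq:lefschetz}
\hh_k(M_G)=
\begin{cases}
\hh_{k-1}(M), & k<0,\\
\hh_{-1}(M)+\vv(M), & k=0,\\
y^{-1}\hh_{k+1}(M), & k>0,
\end{cases}
\end{equation}
with $\vv(M)\ge0$. This defines $\vv(M)$, the Hodge polynomial of the {\em vanishing cohomology} of $M$ with respect to $L$. In particular,
\begin{equation}\label{eq:p0}
\pp_0(M_G)=\pp_{-1}(M)+\vv(M).
\end{equation}
We extend $\vv$ additively to direct sums of pure modules.

\subsection{Examples}

\begin{example}\label{ex:cubic}
Let $Z=\PP^3$, $L=\mathcal O(3)$ and $M=\Q_Z[3]$. Let $D$ be the union of a smooth quadric $X_1$ and a plane $X_2$ which meet along a smooth conic $C$. Then
$$M_D=\IC_{X_1}\oplus\IC_{X_2},\qquad K_D(M)=\Q_C[1].$$
The space $H^0(Z;M_D)$ has dimension $3$, whereas $H^2(D;\Q)$ has dimension $2$. We have $\pp_0(M_D)=y$ and $\pp_0(M_G)=6y$. Since $G$ meets $C$ in six points, $\vv(K_D(M))=5$. Thus the inequality of Theorem \ref{thm:key} below is an equality here.
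\end{example}

\begin{example}\label{ex:nonample}
Let $Z$ be the blow-up of $\PP^2\times\PP^1$ at a point, and let $L$ be the pull-back of $\mathcal O_{\PP^1}(1)$. This bundle is globally generated but not ample. A general member of $|L|$ is a plane, with $h^{1,1}_\pr=0$. One member has as a component the blow-up of a plane at a point, with $h^{1,1}_\pr=1$. So ampleness is needed in Theorem \ref{thm:bezout}.
\end{example}

\begin{example}
Let $Z=\PP^2\times\PP^1$ and $L=\mathcal O(1,1)$. A general member of $|L|$ has $h^{1,1}=2$. A reducible member is the union of $\PP^2$ and $\PP^1\times\PP^1$, whose numbers $h^{1,1}$ add up to $3$. So the additional hypothesis is needed in \eqref{eq:bezout2}.
\end{example}

\begin{example}\label{ex:cone}
Let $\wh X$ be the projective cone over a variety $X$, with vertex a point $o$. Since $\wh X\setminus o$ is a line bundle over $X$, we have
$$\IH^k(\wh X;\Q)=\IH^k(\wh X\setminus o;\Q)=\IH^k(X;\Q)\qquad\text{for } k\le\dim X.$$
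Taking iterated cones over $V^{p+q}_d$ we obtain, in each dimension $n\ge p+q$, a hypersurface of degree $d$ whose number $h^{p,q}$ equals $h^{p,q}(V^{p+q}_d)$.
\end{example}

\section{Inner projections}

In this section we reduce Theorem \ref{thm:main} to the case of hypersurfaces. We use two classical facts. First, a general secant line of a non-degenerate variety of codimension at least $2$ meets it in two points only (the trisecant lemma, see \cite[Ch.~III, \S1]{ACGH}). Second, a projective surface which contains at least two lines through its general point is a plane or a quadric.

\begin{proposition}\label{prop:projection}
Let $X\subset\PP^{n+e}$, $n\ge1$, $e\ge2$, be a non-degenerate projective variety of dimension $n$ and degree $d$. Let $X'\subset\PP^{n+e-1}$ be the closure of its image under the projection from a general point $x\in X$. Then $X'$ is a non-degenerate variety of dimension $n$ and degree $d-1$, and $h^{p,q}(X)\le h^{p,q}(X')$ for all $p$ and $q$.
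\end{proposition}

\begin{proof}
By the trisecant lemma the projection is birational onto $X'$. Since $x$ is a smooth point, $\deg X'=d-1$. Birational curves have the same intersection cohomology, so assume that $n\ge2$.

Let $\widetilde X$ be the blow-up of $X$ at $x$. Its Hodge numbers are obtained from those of $X$ by adding $1$ to $h^{p,p}$ for $1\le p\le n-1$. The projection induces a birational morphism $\rho:\widetilde X\to X'$. Its fibers are finite, except over the closed set $F\subset X'$ which parametrizes the lines on $X$ through $x$. Over a point of $F$ the fiber is the corresponding line. Hence $\dim F\le n-2$.

Let $F_0$ be the union of the $(n-2)$-dimensional components of $F$. We claim that $F_0$ is empty or is a linear space. Indeed, a general linear subspace $\Lambda\ni x$ of codimension $n-2$ contains $\deg F_0$ distinct lines on $X$ through $x$. The variety of pairs $(x,\Lambda)$ with $x\in X\cap\Lambda$ is irreducible. So $X\cap\Lambda$ is a general linear section of $X$, and $x$ is its general point. This section is an irreducible surface of codimension $e\ge2$ in its span $\Lambda$. It is neither a plane nor a quadric, and thus $\deg F_0\le1$.

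Outside $F$ the morphism $\rho$ is finite and birational. By the decomposition theorem,
$$\rho_*\IC_{\widetilde X}\cong\IC_{X'}\oplus R,$$
where $R$ is a direct sum of shifts of simple modules supported in $F$. Let $S$ be the support of one of them, let $s=\dim S\le n-2$, and let $\ell$ be the fiber of $\rho$ over a general point of $S$. By the relative hard Lefschetz theorem, some summand with support $S$ sits in a non-negative degree. Therefore
\begin{equation}\label{eq:fiber}
\bigoplus_{j\ge-s}H^j(\ell;\IC_{\widetilde X}|_\ell)\ne0.
\end{equation}
Consider the ordinary cohomology sheaves $\mathcal I^j$ of $\IC_{\widetilde X}$. For $j>-n$ the support of $\mathcal I^j$ lies in the singular locus and has dimension less than $-j$. Thus $\mathcal I^j|_\ell=0$ for $j\ge-s$. For $-n<j<-s$ the sheaf $\mathcal I^j|_\ell$ has finite support, since $\ell$ contains a smooth point of $\widetilde X$. Finally, $\Q_\ell\to\mathcal I^{-n}|_\ell$ is an isomorphism outside a finite set. The hypercohomology spectral sequence now shows that \eqref{eq:fiber} can hold only if $s=n-2$, and that the sum in \eqref{eq:fiber} is then a quotient of $H^2(\ell;\Q)=\Q(-1)$, placed in degree $-s$.

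It follows that either $R=0$, or $F_0\cong\PP^{n-2}$ and $R=\Q_{F_0}(-1)[n-2]$. In the latter case $R$ contributes $1$ to $h^{p,p}(\widetilde X)$ for $1\le p\le n-1$, and nothing else. In both cases $h^{p,q}(X')\ge h^{p,q}(X)$.
\end{proof}

\section{Comparison of special and general divisors}

We keep the notation of Section \ref{sec:restriction}. Thus $L$ is an ample globally generated line bundle on a projective variety $Z$, the set $D$ is the zero set of an arbitrary section of $L$, and $G\in|L|$ is general.

\subsection{One divisor}

\begin{theorem}\label{thm:key}
For any pure module $M$ on $Z$ we have
$$\pp_0(M_D)+y\,\vv(K_D(M))\le\pp_0(M_G).$$
In particular, $\pp_0(M_D)\le\pp_0(M_G)$.
\end{theorem}

We postpone the proof to Section \ref{sec:proof}. The second term on the left allows us to control non-primitive classes as well.

\begin{lemma}\label{lem:van}
Suppose that $L=A\otimes B$ with $A$ and $B$ ample and globally generated. Then $\vv(M)\ge\hh_{-1}(M)$ for any pure module $M$ on $Z$.
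\end{lemma}

\begin{proof}
We use induction on the dimension of the support of $M$. If the support is finite or empty, then $\hh_{-1}(M)=0$.

Take general $G'\in|A|$ and $G''\in|B|$, and put $D=G'\cup G''$ and $N=(M_{G'})_{G''}$. The Mayer--Vietoris triangle gives an exact sequence
$$0\to N\to Q_D(M)\to M_{G'}\oplus M_{G''}\to0.$$
If $M$ has weight $w+1$, the outer terms are pure of weights $w-1$ and $w$. Hence $M_D=M_{G'}\oplus M_{G''}$ and $K_D(M)=N$. Formula \eqref{eq:p0} for $A$ and for $B$ gives $\pp_0(M_D)\ge2\pp_{-1}(M)$. By Theorem \ref{thm:key} and formula \eqref{eq:p0} for $L$, we get
$$\vv(M)\ge\pp_{-1}(M)+y\,\vv(N).$$
By induction and \eqref{eq:lefschetz}, $\vv(N)\ge\hh_{-1}(N)=\hh_{-3}(M)$. It remains to recall that $\pp_{-1}(M)+y\,\hh_{-3}(M)=\hh_{-1}(M)$.
\end{proof}

\begin{proposition}\label{prop:full}
Suppose that $L=A\otimes B$ with $A$ and $B$ ample and globally generated. Then $\hh_0(M_D)\le\hh_0(M_G)$ for any pure module $M$ on $Z$ and any $D$.
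\end{proposition}

\begin{proof}
Let $M$ have weight $w+1$. Take the cohomology sequence of
$$0\to W_{w-1}Q_D(M)\to Q_D(M)\to M_D\to0,$$
and apply \eqref{eq:weak}, \eqref{eq:lefschetz} and Lemma \ref{lem:van}. We obtain
$$\hh_{-2}(M_D)\le\hh_{-3}(M)+\hh_{-1}(K_D(M))\le\hh_{-2}(M_G)+\vv(K_D(M)).$$
Multiply this by $y$ and add the inequality of Theorem \ref{thm:key}.
\end{proof}

\subsection{Several divisors}

\begin{proof}[Proof of Theorem \ref{thm:bezout}]
Let $D_i$ be the zero set of $s_i$. For a pure module $M$ we write $M_{D_1\dots D_c}$ for $(\dots(M_{D_1})\dots)_{D_c}$.

Fix $j$. Put $Z_0=Z$, and let $Z_i$ be an irreducible component of $Z_{i-1}\cap D_i$ containing $X_j$. Then $Z_c=X_j$. At each of the $c$ steps the dimension drops by at most $1$, and it drops by $c$ in total. So $Z_{i-1}\not\subset D_i$ for all $i$. By Lemma \ref{lem:component}, $\IC_{X_j}$ is a direct summand of $(\IC_Z)_{D_1\dots D_c}$. The simple modules $\IC_{X_j}$ are pairwise distinct, so their direct sum is a summand as well.

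Let $\eta$ stand for $\pp_0$ or, under the additional hypothesis of the theorem, for $\hh_0$. We claim that for any pure $M$
\begin{equation}\label{eq:iterate}
\eta(M_{D_1\dots D_c})\le\eta(M_{G_c\dots G_1}),
\end{equation}
where the divisors $G_c\in|L_c|,\dots,G_1\in|L_1|$ are chosen general one after another. Indeed, Theorem \ref{thm:key} (respectively, Proposition \ref{prop:full}) and \eqref{eq:commute} give
$$\eta(M_{D_1\dots D_c})\le\eta(M_{D_1\dots D_{c-1}G_c})=\eta\big((M_{G_c})_{D_1\dots D_{c-1}}\big),$$
and \eqref{eq:iterate} follows by induction on $c$.

The Hodge numbers of $G_1\cap\dots\cap G_c$ are constant on a dense open subset of $|L_1|\times\dots\times|L_c|$, and we may make our choice within this subset. For $M=\IC_Z$ the right-hand side of \eqref{eq:iterate} is then $\eta(\IC_Y)$. Since $\eta$ is additive and non-negative, the left-hand side is at least $\sum_j\eta(\IC_{X_j})$. We conclude by \eqref{eq:ic}.
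\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Put $k=p+q$, and cut $X$ by $n-k$ general hyperplanes. As $k\ge1$, the result is an irreducible non-degenerate subvariety of $\PP^{k+e}$ of degree $d$. By \eqref{eq:weak} the number $h^{p,q}$ does not decrease. Apply Proposition \ref{prop:projection} to this variety $e-1$ times. We get an irreducible non-degenerate hypersurface $X'\subset\PP^{k+1}$ of degree $m=d-e+1$ such that $h^{p,q}(X)\le h^{p,q}(X')$. In particular, $m\ge2$. Inequality \eqref{eq:bezout2} for $Z=\PP^{k+1}$, $c=1$ and $L_1=\mathcal O(m)$ gives $h^{p,q}(X')\le h^{p,q}(V^k_m)$. This proves the theorem.

Denote by $\Sigma_d$ the set in \eqref{eq:a}. For any vector $u\in\{0,1\}^{k+2}$ with $q+1$ non-zero entries we have $\Sigma_{d-1}+u\subset\Sigma_d$. There are at least two such vectors, and distinct translates of a non-empty finite set are distinct sets. Hence $a^{p,q}(d-1)\le a^{p,q}(d)$, and the inequality is strict if $a^{p,q}(d)>0$. The corollary now follows from the theorem and Example \ref{ex:cone}.
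\end{proof}

\section{Proof of Theorem \ref{thm:key}}\label{sec:proof}

The argument has three steps. We first express the limiting mixed Hodge structure of a pencil of hyperplane sections through a module $\Phi$ of vanishing cycles (Proposition \ref{prop:pencil}). Next we pass to cones and define a non-negative additive invariant $\ee$ of conical modules (Lemma \ref{lem:e}). Finally we apply the first step to two pencils, one on the base and one on the cone. This bounds the invariant $\ee$ of the vanishing cycles on the cone (Proposition \ref{prop:two}), and the theorem is read off from the stalks at the vertex.

\subsection{Reductions and notation}
The linear system $|L|$ defines a finite morphism from $Z$ to a projective space. Direct image under a finite morphism is exact, preserves weights and cohomology groups, and commutes with restriction to hyperplanes. If the section defining $D$ is zero, then $Q_D(M)=0$ and there is nothing to prove. So we may assume that $Z=P$ is the space of lines in a vector space $V$, that $L=\mathcal O(1)$, and that $D=\{f=0\}$ is a hyperplane.

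Removing the summands of $M$ supported in $D$ does not change the left-hand side of the inequality and does not increase the right-hand side. So we assume that there are no such summands. Let $w+1$ be the weight of $M$. Put $Q=Q_D(M)=M|_D[-1]$ and
\begin{equation}\label{eq:Phi}
\Phi=\Phi_D(M)=\bigoplus_{m\ge1}\ \bigoplus_{k\ge m}\big(\Gr^W_{w-k}Q\big)(-m).
\end{equation}
The part of this sum with $m=1$ is $K_D(M)(-1)$.

We denote by $\psi_t$ and $\varphi_t$ the functors of nearby and vanishing cycles of a function $t$, shifted so as to be exact on modules. The subscript $1$ indicates their unipotent parts. The following description of the vanishing cycles is well known, cf. \cite{DS}.

\begin{lemma}\label{lem:Phi}
Let $t$ be an equation of $D$ on an open set $U\subset P$. Then $Q|_U$ is a submodule of $\psi_{t,1}(M|_U)$, and $\Gr^W$ of the quotient is isomorphic to $\Phi|_U$.
\end{lemma}

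\begin{proof}
We work over $U$. Let $\mathrm N:\psi_{t,1}M\to\psi_{t,1}M(-1)$ be the logarithm of the monodromy. Since $M$ is pure of weight $w+1$ and has no summand supported in $D$, we have $Q=\ker\mathrm N$, and the weight filtration of $\psi_{t,1}M$ is the monodromy filtration of $\mathrm N$ centered at $w$ (see \cite[5.1]{Saito1} and \cite[2.24]{Saito2}). The Lefschetz decomposition for $\mathrm N$ thus reads
$$\Gr^W\psi_{t,1}M\cong\bigoplus_{k\ge0}\ \bigoplus_{m=0}^k\big(\Gr^W_{w-k}Q\big)(-m),$$
and $\Gr^WQ$ is the part with $m=0$.
\end{proof}

\subsection{The limiting mixed Hodge structure of a pencil}
Let $H=\{g=0\}$ be a hyperplane different from $D$. Consider the pencil $D_t=\{f=tg\}$, $t\in\C$, and its total space
$$\mathcal X=\{(x,t)\in P\times\C\ :\ x\in D_t\}.$$
Let $M_{\mathcal X}$ be the pull-back of $M$ to $\mathcal X$. It is a complex of modules. We call $H$ {\em admissible} if the stalks of $\varphi_tM_{\mathcal X}$ vanish at all points of $D\cap H$.

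The absence of vanishing cycles along the base locus of a general pencil was observed, for constant coefficients, by Parusi\'nski and Pragacz \cite[Proposition 5.1]{PP}; see also \cite[Proposition 4.1]{MSS} and \cite{MPT}. We include a proof for arbitrary coefficients.

\begin{lemma}\label{lem:product}
Let $\mathcal F$ be a constructible complex on a complex manifold $U$, and let $f$ be a holomorphic function on $U$. Let $\mathcal N$ be the pull-back of $\mathcal F$ to
$$\{(x,u,t)\in U\times\C\times\C\ :\ f(x)=tu\}.$$
Then the stalks of $\varphi_t\mathcal N$ vanish at all points with $u=t=0$.
\end{lemma}

\begin{proof}
Take such a point $(x_0,0,0)$. Up to the shift, the stalk of the nearby cycles is the direct limit, over the neighborhoods $B$ of $x_0$ and over $\alpha,\beta\to0$, of the cohomology of the sets
$$\{(x,u,\tau)\ :\ x\in B,\ \ |u|<\alpha,\ \ |e^\tau|<\beta,\ \ f(x)=e^\tau u\}$$
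with coefficients in the pull-back of $\mathcal F$. Eliminating $u$, we identify such a set with
$$\{(x,\tau)\in B\times\C\ :\ |f(x)|/\alpha<e^{\operatorname{Re}\tau}<\beta\}.$$
Its projection to $B$ is a trivial $\R^2$-bundle over the neighborhood $B\cap\{|f|<\alpha\beta\}$ of $x_0$. Hence the canonical map from the stalk $\mathcal F_{x_0}$ to the direct limit is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:admissible}
A general hyperplane is admissible.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the pull-back of $M$ to the total space of all the pencils,
$$\{(x,g,t)\in P\times V^*\times\C\ :\ f(x)=tg(x)\}.$$
On an affine chart of $P$ the forms $f$ and $g$ become affine functions. As coordinates on the product of this chart with $V^*$ we may take the point $x$, the linear part of $g$, and the value $u=g(x)$. By Lemma \ref{lem:product}, the stalks of $\varphi_t\mathcal N$ vanish wherever $g(x)=0$.

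Extend $\mathcal N$ by zero to $P\times V^*\times\C$. Choose a Whitney stratification for which it is constructible and $\{t=0\}$ is a union of strata. For general $g$ the submanifold $P\times\{g\}\times\C$ is transversal to all strata. Vanishing cycles commute with restriction to such a submanifold \cite[Lemma 4.3.4]{Schurmann}, and the statement follows.
\end{proof}

For $t$ outside a finite set, the groups $H^k(D_t;M[-1])$ form a variation of mixed Hodge structure $\VV^k$. Let $\VV^k_{\lim}$ be its limiting mixed Hodge structure at $t=0$. It has the same Hodge polynomial as a fiber of $\VV^k$. Let $\VV^k_{\lim,1}$ be its direct summand on which the monodromy is unipotent.

\begin{proposition}\label{prop:pencil}
If $H$ is admissible, then
$$\sum_k(-1)^k\,\hh(\VV^k_{\lim,1})=\chi(D;Q)+\chi(D\setminus H;\Phi).$$
\end{proposition}

\begin{proof}
The morphism $t:\mathcal X\to\C$ is projective, and nearby cycles commute with projective direct images \cite[2.14]{Saito2}. So the left-hand side equals $\chi(D;\psi_{t,1}M_{\mathcal X})$. Over $P\setminus H$ the projection $\mathcal X\to P$ is an isomorphism, and $t=f/g$. By Lemma \ref{lem:Phi}, the set $D\setminus H$ contributes $\chi(D\setminus H;Q)+\chi(D\setminus H;\Phi)$. Along $D\cap H$ the canonical morphism $Q\to\psi_{t,1}M_{\mathcal X}$ is an isomorphism, because its cone is $\varphi_{t,1}M_{\mathcal X}$. So $D\cap H$ contributes $\chi(D\cap H;Q)$.
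\end{proof}

\subsection{Conical modules}
Let $\wh P$ be the space of lines in $V\oplus\C$, and let $z$ be the coordinate on the summand $\C$. Thus $\wh P$ is the union of $V$ and the hyperplane at infinity $P_\infty=\{z=0\}$. Let $o\in V$ be the origin. The projection $\pi:\wh P\setminus o\to P$ is a line bundle with zero section $P_\infty$.

For a pure module $S$ of weight $k$ on $P$ we denote by $\wh S$ the intermediate extension of $\pi^*S[1]$ to $\wh P$. It is pure of weight $k+1$. We extend this notation to direct sums of pure modules.

\begin{lemma}\label{lem:stalk}
The stalk $\wh S_o$ has no cohomology in non-negative degrees, and
$$\hh\big(H^{k-1}(\wh S_o)\big)=\pp_k(S)\qquad\text{for } k\le0.$$
\end{lemma}

\begin{proof}
Let $j:V\setminus o\to V$ be the inclusion. The stalk of the intermediate extension at $o$ is the truncation in negative degrees of the stalk of $j_*\pi^*S[1]$. Since $\pi^*S$ is invariant under dilations, the cohomology of the latter stalk in degree $k-1$ is $H^k(V\setminus o;\pi^*S)$. The Gysin sequence of the $\C^*$-bundle $V\setminus o\to P$ reads
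\begin{multline*}
H^{k-2}(P;S)(-1)\to H^k(P;S)\to H^k(V\setminus o;\pi^*S)\\
\to H^{k-1}(P;S)(-1)\to H^{k+1}(P;S).
\end{multline*}
For $k\le0$ the first and the last arrows are injective by the hard Lefschetz theorem.
\end{proof}

We say that a module on $\wh P$ is {\em conical with base $S$} if it has the form $N=\wh S\oplus T$, where $S$ is a direct sum of pure modules on $P$, and $T$ is a direct sum of pure Hodge structures placed at $o$. For such a module put
\begin{equation}\label{eq:e}
\ee(N)=\chi(o;N)+\chi(P;S)-y\,\chi(G;S),
\end{equation}
where $G\subset P$ is a general hyperplane.

\begin{lemma}\label{lem:e}
We have $\ee(\wh S\oplus T)=y\,\vv(S)+\hh(T)$. In particular, $\ee$ is non-negative.
\end{lemma}

\begin{proof}
The summand $T$ contributes $\hh(T)$, so let $T=0$. Write $\hh_k=\hh_k(S)$. Lemma \ref{lem:stalk} gives
$$\chi(o;\wh S)+\chi(P;S)=\sum_{k\ge1}(-1)^k\hh_k+y\sum_{k\le-2}(-1)^k\hh_k.$$
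Since $\chi(G;S)=-\chi(G;S_G)$, formula \eqref{eq:lefschetz} gives
$$-y\,\chi(G;S)=y\,\vv(S)-\sum_{k\ge2}(-1)^k\hh_k-y\sum_{k\le-1}(-1)^k\hh_k.$$
The sum of the two expressions is $y\,\vv(S)-\hh_1+y\,\hh_{-1}$, and $\hh_1=y\,\hh_{-1}$.
\end{proof}

\subsection{Two pencils}
Let $\wh D=\{f=0\}\subset\wh P$ be the cone over $D$. The module $\wh M$ is pure of weight $w+2$ and has no summand supported in $\wh D$. Put
$$\mathcal Q=Q_{\wh D}(\wh M)=\wh M|_{\wh D}[-1],\qquad \mathcal K=K_{\wh D}(\wh M),\qquad \Psi=\Phi_{\wh D}(\wh M).$$
Outside $o$ we have $\mathcal Q=\pi^*Q[1]$, and $\pi^*[1]$ is an exact functor which raises weights by $1$. By semisimplicity, the pure module $\Gr^W_{k+1}\mathcal Q$ is conical with base $\Gr^W_kQ$. Consequently, $\Gr^W_{w+1}\mathcal Q$, $\mathcal K$ and $\Psi$ are conical with bases $M_D$, $K_D(M)$ and $\Phi$, respectively.

\begin{proposition}\label{prop:two}
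We have $\ee(\Psi)\le y\,\vv(M)$.
\end{proposition}

\begin{proof}
First consider the module $\wh M$ and the pencil $\{f=tz\}$ on $\wh P$. Over an affine chart of $P$ the line bundle $\pi$ is trivial, $\wh M$ is pulled back from the base, and $z$ becomes the coordinate along the fiber. By Lemma \ref{lem:product}, the hyperplane $P_\infty$ is admissible. For $t\ne0$ the hyperplane $\{f=tz\}$ misses $o$ and projects isomorphically onto $P$. The restriction of $\wh M[-1]$ to it is $M$. So the variations $\VV^k$ are constant with fibers $H^k(P;M)$, and Proposition \ref{prop:pencil} gives
$$\chi(P;M)=\chi(\wh D;\mathcal Q)+\chi(\wh D\setminus P_\infty;\Psi).$$
The sets $\wh D\setminus o$ and $\wh D\setminus(P_\infty\cup o)$ are a line bundle and a $\C^*$-bundle over $D$. Taking the shifts into account, we find
\begin{align*}
\chi(\wh D;\mathcal Q)&=-\chi(o;\wh M)-y\,\chi(D;Q),\\
\chi(\wh D\setminus P_\infty;\Psi)&=\chi(o;\Psi)-(y-1)\,\chi(D;\Phi).
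\end{align*}
Solve these three equations for $\chi(o;\Psi)$ and substitute the result in \eqref{eq:e}. As $\Phi$ is supported in $D$, we get
\begin{equation}\label{eq:first}
\ee(\Psi)=\chi(o;\wh M)+\chi(P;M)+y\big(\chi(D;Q)+\chi(D\setminus G;\Phi)\big).
\end{equation}

Now consider the module $M$ and the pencil on $P$ spanned by $D$ and a general hyperplane $G$, which is admissible by Lemma \ref{lem:admissible}. All but finitely many members of this pencil lie in the open set of Section \ref{sec:general}. Hence $\hh(\VV^k_{\lim})=\hh_k(M_G)$ for all $k$, and the monodromy of $\VV^k$ is trivial for $k\ne0$. Passing to unipotent parts thus changes only the term with $k=0$, and can only decrease it. By Proposition \ref{prop:pencil},
\begin{equation}\label{eq:second}
\chi(D;Q)+\chi(D\setminus G;\Phi)\le\chi(G;M_G)=-\chi(G;M).
\end{equation}
Together, \eqref{eq:first} and \eqref{eq:second} say that $\ee(\Psi)\le\ee(\wh M)$. By Lemma \ref{lem:e}, $\ee(\wh M)=y\,\vv(M)$.
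\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
Write $\mathcal K=\wh{K_D(M)}\oplus T$ with $T$ supported at $o$. By \eqref{eq:Phi}, the module $\Psi$ is the direct sum of $\mathcal K(-1)$ and another conical module. Since $\ee$ is additive and non-negative, $y\,\ee(\mathcal K)\le\ee(\Psi)$. Lemma \ref{lem:e} and Proposition \ref{prop:two} then give
\begin{equation}\label{eq:upper}
\hh(T)+y\,\vv(K_D(M))\le\vv(M).
\end{equation}

To bound $T$ from below, take the stalks at $o$ in the exact sequence
$$0\to W_w\mathcal Q\to\mathcal Q\to\Gr^W_{w+1}\mathcal Q\to0.$$
We obtain an exact sequence of mixed Hodge structures
$$H^{-1}(\mathcal Q_o)\to H^{-1}\big((\Gr^W_{w+1}\mathcal Q)_o\big)\to H^0\big((W_w\mathcal Q)_o\big),$$
whose terms we evaluate by Lemma \ref{lem:stalk}. The first term is $H^{-2}(\wh M_o)$, with Hodge polynomial $\pp_{-1}(M)$. The second has Hodge polynomial $\pp_0(M_D)$, because a module supported at $o$ has no stalk cohomology in degree $-1$. Since $\Gr^WW_w\mathcal Q=\mathcal K$, the Hodge polynomial of the third is at most $\hh(H^0(\mathcal K_o))=\hh(T)$. Therefore
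\begin{equation}\label{eq:lower}
\pp_0(M_D)\le\pp_{-1}(M)+\hh(T).
\end{equation}
Adding \eqref{eq:upper} and \eqref{eq:lower} and using \eqref{eq:p0}, we arrive at
\[
\pp_0(M_D)+y\,\vv(K_D(M))\le\pp_{-1}(M)+\vv(M)=\pp_0(M_G).\qedhere
\]
\end{proof}

\end{document}
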